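\documentclass[letterpaper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{\bf Optimal Hessian estimates for equations\\ of special Lagrangian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the interior estimate $|D^2u(0)|\le\exp[C(1+\osc u)^2]$ for every concave Hessian equation that is Lipschitz in $x$ and degenerates no faster than the critical special Lagrangian equation. The exponent $2$ is optimal in this class. We then determine, in all dimensions, which elliptic equations $\sum c_j\sigma_j(D^2u)=0$ have interior regularity.
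\end{abstract}

\section{Introduction}

We consider the Hessian equation
\begin{equation}\label{eq}
F(\lambda(D^2u),x)=0
\end{equation}
in the unit ball $B_1\subset\R^n$, $n\ge2$, where $\lambda=(\lambda_1,\dots,\lambda_n)$ are the eigenvalues. Some equations of this form have purely interior Hessian estimates although they are not uniformly elliptic. One is the generalized special Lagrangian equation
\begin{equation}\label{gslag}
\sum_{i=1}^n\arctan\frac{\lambda_i}{f(x)}=\Theta,\qquad \Theta\ge\frac\pi2(n-2),
\end{equation}
for which Zhou \cite{Zho24} needs only a positive Lipschitz twist $f$. Others, such as $\sigma_3=1$, have singular solutions. We ask which structure is responsible for the estimate, and how large the Hessian can be.

Only the zero set of $F$ matters. If the equation reads $\lambda\in\partial\cK_x$, where $\cK_x$ is a convex domain whose inner normals have positive entries, we take for $F(\lambda,x)$ the number such that $\lambda-F\one\in\partial\cK_x$, with $\one=(1,\dots,1)$. This is the canonical operator of Harvey-Lawson \cite{HL19}. For any other defining function $P$ we have $F_i:=\partial F/\partial\lambda_i=P_i/\sum_jP_j$ on $\partial\cK_x$.

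We say that (\ref{eq}) is of \emph{special Lagrangian type} if $F$ and $F_i$ are continuous on $\R^n\times\overline B_1$ and, for some $\Lambda\ge1$,
\begin{itemize}
\item[(H1)] $F$ is symmetric and concave in $\lambda$, and $F(\lambda+t\one,x)=F(\lambda,x)+t$;
\item[(H2)] $|F(0,x)|\le\Lambda$ and $|F(\lambda,x)-F(\lambda,y)|\le\Lambda|x-y|$;
\item[(H3)] $F_i(\lambda,x)\ge\Lambda^{-1}(1+\lambda_i^+)^{-2}$ for all $i$ whenever $F(\lambda,x)=0$.
\end{itemize}
Condition (H3) compares the linearized operator with the inverse metric $(1+\lambda_i^2)^{-1}$ of the graph $(x,Du)$. No divergence structure is assumed, and solutions need not be semiconvex.

Our main results are the following.

\begin{theorem}\label{T1}
Let (\ref{eq}) be of special Lagrangian type and let $u\in C^3(B_1)$ be a solution. Then
$$|D^2u(0)|\le\exp\big[C(n,\Lambda)(1+\osc_{B_1}u)^2\big].$$
\end{theorem}

For the special Lagrangian equation in the plane, the sharp bound is the exponential of a linear function of the gradient \cite{WY09b}. In general, however, the square cannot be lowered, even with constant coefficients. The operator below is the one used by Brendle-Huisken \cite{BH17} for two-convex flows.

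\begin{theorem}\label{T2}
The equation
\begin{equation}\label{bh}
\sum_{i<j}\frac1{\lambda_i+\lambda_j}=1,\qquad\lambda_i+\lambda_j>0\quad(i<j),
\end{equation}
is of special Lagrangian type. When $n=4$ there is $c>0$ such that, for every large $G$, it has a smooth solution in $B_1$ with $\osc_{B_1}u\le G$ and $|D^2u(0)|\ge e^{cG^2}$.
\end{theorem}

\begin{theorem}[Interior Regularity]\label{T3}
Let (\ref{eq}) be of special Lagrangian type. For each $\varphi\in C^0(\partial B_1)$ it has a unique viscosity solution in $C^0(\overline B_1)$ with boundary values $\varphi$. Every continuous viscosity solution in $B_1$ lies in $C^{2,\alpha}_{loc}(B_1)$ for all $\alpha\in(0,1)$ and obeys the estimate of Theorem \ref{T1}. It is smooth if $F$ is smooth.
\end{theorem}

The Hessian, Hessian quotient and special Lagrangian equations all have the form
\begin{equation}\label{poly}
p(\lambda)=\sum_{j=0}^kc_j\sigma_j(\lambda)=0,\qquad c_k\ne0,\quad 1\le k\le n.
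\end{equation}
For this family we obtain a complete answer, with no convexity assumption. An \emph{elliptic branch} is a connected component $\Sigma$ of $\{p=0\}$ on which $\partial_1p,\dots,\partial_np$ are nonzero and have the same sign. Put $q(t)=p(t\one)$, and consider the condition
\begin{itemize}
\item[(R)] each of $q,q',\dots,q^{(k-1)}$ has a real root, and their largest real roots satisfy $r_0>r_1>\dots>r_{k-1}$.
\end{itemize}

\begin{theorem}[Classification]\label{T4}
Let $\Sigma$ be an elliptic branch of (\ref{poly}). For the equation $\lambda(D^2u)\in\Sigma$ the following are equivalent.
\begin{itemize}
\item[(i)] For smooth solutions in $B_1$, $|D^2u(0)|$ is bounded in terms of an upper bound for $\|Du\|_{L^\infty(B_1)}$.
\item[(ii)] Every continuous viscosity solution is smooth.
\item[(iii)] After replacing $u$ by $-u$ if necessary, (R) holds and $r_0\one\in\Sigma$.
\item[(iv)] After replacing $u$ by $-u$ if necessary, the equation is of special Lagrangian type.
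\end{itemize}
\end{theorem}

\begin{theorem}\label{T5}
Let $c_k=1$ and $c_0,\dots,c_{k-1}\in C^{0,1}(\overline B_1)$, and suppose that (R) holds at each $x\in\overline B_1$. Then $r_0(x)\one$ lies on an elliptic branch $\Sigma_x$, and the equation $\lambda(D^2u)\in\Sigma_x$ is of special Lagrangian type. In particular Theorems \ref{T1} and \ref{T3} apply to it.
\end{theorem}

Condition (R) is easy to test. It holds whenever $q$ has $k$ distinct real roots. For (\ref{gslag}) we have $r_j=f\cot\frac{n\pi/2-\Theta}{n-j}$, so we recover the estimate of \cite{Zho24} with an explicit bound. For $\sigma_k/\sigma_l=f>0$ it holds exactly when $k-l\le2$. For $\sigma_k+a\sigma_{k-1}=1$ it holds exactly when $a\ne0$ if $k=3$, and exactly when $a<0$ if $k\ge4$. It also holds for $\det D^2u=1+\epsilon\sigma_{n-2}$ with any $\epsilon>0$.

The power $-2$ in (H3) cannot be replaced by $-2-\epsilon$, see Remark \ref{power}. Lipschitz continuity in (H2) cannot be replaced by H\"older continuity, by the example for $\sigma_3/\sigma_1$ in \cite{Zho24}. We do not claim that (H3) is necessary outside the family (\ref{poly}), or that the square in Theorem \ref{T1} is needed for each single equation.

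To prove Theorem \ref{T1} we apply the maximum principle to
$$u(y)-u(x)-Du(x)\cdot(y-x)-\Phi(x,y-x),$$
where $\Phi$ is modeled on the solution of $1/w''=\epsilon+K|s|$ on the line. At a positive maximum, $y-x$ is almost an eigenvector of $D^2u(x)$ with a large eigenvalue $A$, while the second derivative of $u$ at $y$ in that direction is at most some $t<A$. We compare the equations at $x$ and $y$ through the reflection that exchanges the two points. By (H3), raising an eigenvalue from $t$ to $A$ raises $F$ by at least a multiple of $1/t-1/A\ge K|x-y|/2$. For large $K$ this exceeds both the Lipschitz error and the cost of localization. The equation is differentiated only once, and no Jacobi inequality is needed.

Doubling the variables with a reflection goes back to Ishii-Lions \cite{IL90}. Our function is a flat analogue of the noncollapsing function of Andrews \cite{And12} and Andrews-Langford-McCoy \cite{ALM13}. Hung-Liu-Trudinger \cite{HLT26} have recently used two-point and three-point maximum principles for the $\sigma_2$ and Monge-Amp\`ere equations.

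Interior Hessian estimates begin with Heinz \cite{Hei59} in the plane. For $\sigma_2=1$ they are due to Warren-Yuan \cite{WY09a} when $n=3$, Shankar-Yuan \cite{SY25} when $n=4$, and Li-Wu \cite{LW26a} in all dimensions. Chen-Zhou-Zhu \cite{CZZ26} allowed a H\"older right hand side. Wang-Yuan \cite{WY14} treated (\ref{gslag}) with $f=1$, with the bound $C\exp(C\|Du\|_\infty^{2n-2})$, and with the power $2n-4$ at the critical phase. For $\sigma_k/\sigma_l$ with $k-l\le2$, estimates were proved by Lu \cite{Lu25} when $k=n$, by Dong-Zhang \cite{DZ26} for semiconvex solutions, and, for constant right hand sides, by Wu \cite{Wu26} when $2k>n$ and by Qiu-Yan \cite{QY26} and Li-Wu \cite{LW26b} in general.

The paper \cite{LW26b} is the closest to Theorem \ref{T1}. Inequality (H3) for quotients appears there and in \cite{Wu26}, and Li-Wu extend their argument to a class of general Hessian equations. Their proof differentiates the equation twice and ends with a compactness argument, so it reaches neither Lipschitz coefficients nor an explicit bound. Singular solutions were constructed by Pogorelov \cite{Pog78}, Urbas \cite{Urb90} and Lu \cite{Lu25}, and at subcritical phases by Nadirashvili-Vl\u adu\c t \cite{NV10} and Wang-Yuan \cite{WY13}. The non-strict form of (R) is the right-Noetherian condition of Lin \cite{Lin23}, who used it to prove convexity of the level set when $k=n$.

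\begin{notation}
We write $M[\xi]=\xi^TM\xi$, $F(M,x)=F(\lambda(M),x)$ and $s^\pm=\max(\pm s,0)$. Subscripts on functions denote derivatives. At a point where $D^2u$ is diagonal, $a_i=F_i(\lambda(D^2u),x)$.
\end{notation}

\section{Preliminary inequalities}

\subsection{The operator}

By (H1), $\sum F_i=1$, and $F_i$ is unchanged when $\lambda$ is translated along $\one$. Hence $F_i>0$ everywhere, and (H3) holds on the whole set $\{F\ge0\}$. Symmetry and concavity give
\begin{equation}\label{order}
\lambda_i>\lambda_j\ \Longrightarrow\ F_i\le F_j,
\end{equation}
\begin{equation}\label{trace}
F(0,x)+\min_i\lambda_i\le F(\lambda,x)\le F(0,x)+\frac1n\sum_i\lambda_i.
\end{equation}
In particular solutions satisfy $\Delta u\ge-n\Lambda$. It is standard that $F(M,x)$ is concave and $C^1$ in $M$, with derivative $\diag(F_i)$ at a diagonal matrix; see \cite{CNS85}.

If $u\in C^3$ solves (\ref{eq}), then $|F(D^2u(x+h),x)|\le\Lambda|h|$ by (H2). So at a point where $D^2u$ is diagonal,
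\begin{equation}\label{diff}
\Big|\sum_ia_iu_{ii\xi}\Big|\le\Lambda|\xi|,\qquad\xi\in\R^n.
\end{equation}
The hypotheses are preserved under the rescaling $R^{-2}u(x_0+Rx)$ with $R\le1$.

\begin{lemma}\label{gain}
Let $1\le t\le A$ and $t^3\ge2nA$. Suppose that $F(N,y)=0$, $N\ge-2nAI$, and $N[\omega]\le t$ for a unit vector $\omega$. Then
$$F\big(N+(A-t)\omega\otimes\omega,y\big)\ge\frac1{9\Lambda}\Big(\frac1t-\frac1A\Big).$$
\end{lemma}
\begin{proof}
For $s\in[t,A]$ let $N_s=N+(s-t)\omega\otimes\omega$, and diagonalize it, with eigenvalues $\mu_i$. Since $F(N_s,y)\ge0$, (H3) gives
$$\frac d{ds}F(N_s,y)\ge\frac1\Lambda\sum_i\frac{\omega_i^2}{(1+\mu_i^+)^2}.$$
It suffices to show that the sum is at least $(3s)^{-2}$. This is clear if $w=\sum_{\mu_i<0}\omega_i^2\ge s^{-2}$. Otherwise
$$\sum_i\omega_i^2\mu_i^+\le N_s[\omega]+2nAw\le 2s,$$
and by Jensen's inequality the sum is at least $(1+2s)^{-2}\ge(3s)^{-2}$.
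\end{proof}

\subsection{The comparison function}

Given $K>0$ and a $C^2$ function $\psi(x)$, let
\begin{equation}\label{Phi}
\phi(r)=\frac{(1+r)\ln(1+r)-r}K,\qquad\Phi(x,z)=e^{-\psi(x)}\phi\big(e^{\psi(x)}|z|\big).
\end{equation}
At a point with $z\neq0$ we write $\rho=|z|$, $\omega=z/\rho$, $r=e^\psi\rho$, $l=\ln(1+r)$, and
$$A=\frac l{K\rho},\quad t=\frac r{K\rho(1+r)}=\frac{e^{\psi-l}}K,\quad b=\frac{r-l}{Kr},\quad\nu=\frac{A\rho}b=\frac{rl}{r-l},\quad\gamma=\frac{t\rho}b-1.$$
Let $T=D_z^2\Phi=t\,\omega\otimes\omega+A(I-\omega\otimes\omega)$. Direct differentiation gives
\begin{equation}\label{DPhi}
D_z\Phi=Az,\qquad D_x\Phi=b\rho D\psi,\qquad D^2\Phi[(\xi,\tau)]=T[\tau+\psi_\xi z]+b\rho(\psi_{\xi\xi}-\psi_\xi^2),
\end{equation}
where $\xi$ and $\tau$ are the increments of $x$ and $z$.

\begin{lemma}\label{calc}
We have
\begin{gather}
\nu\ge2,\qquad\nu(\nu-2)\le r,\qquad b\le\frac1K,\qquad\frac{b\nu}r\le\frac1K,\label{c1}\\
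\frac1t-\frac1A\ge\frac{K\rho}2,\qquad A\le(1+l)t,\qquad\gamma A=(A-t)\frac\nu r,\qquad0<\gamma\le1.\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
The inequalities $2r/(2+r)\le l\le r/\sqrt{1+r}$ give $2\le\nu\le1+\sqrt{1+r}$. Also $b\nu/r=l/(Kr)$. This proves (\ref{c1}). Next,
$$\frac1t-\frac1A=K\rho\Big(1-\frac1\nu\Big),\quad\frac At=l+\frac lr,\quad A-t=\frac{(1+r)l-r}{K\rho(1+r)},\quad\gamma=\frac{(1+r)l-r}{(1+r)(r-l)}.$$
Finally, $\gamma\le1$ because $r-l=\int_0^r\frac s{1+s}\,ds\ge\frac{r^2}{2(1+r)}$.
\end{proof}

\section{The Two-Point Inequality}

This section contains the main step. It divides the logarithm of a Hessian bound by four, as long as that logarithm is large compared with the square of the gradient.

\begin{prop}\label{key}
There is $C_0=C_0(n,\Lambda)$ with the following property. Let (H1)--(H3) hold on $\overline B_2$, let $u\in C^3(\overline B_2)$ solve (\ref{eq}), and let $G\ge1+\|Du\|_{L^\infty(B_2)}$. If
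$$\ell\ge C_0G^2\qquad\text{and}\qquad D^2u\le e^{4\ell}I\ \text{ in }B_2,$$
then $D^2u(0)<e^\ell I$.
\end{prop}

\begin{proof}
Define $\Phi$ by (\ref{Phi}) with
$$K=\frac\ell{8G},\qquad\kappa=\frac1{16G^2},\qquad\psi=\ell+4\ell|x|^2-\frac\kappa2|Du|^2.$$
We take $C_0$ so large that $K\ge4n$. We will also use that $\ell\ge C_0$ is large, that $K\le\ell$, and that $G\le\sqrt\ell$. We claim that
\begin{equation}\label{twopoint}
Z(x,z):=u(x+z)-u(x)-Du(x)\cdot z-\Phi(x,z)\le0\qquad\text{for }|x|\le1,\ |z|\le1.
\end{equation}
Taking $x=0$ and $z\to0$ then gives $D^2u(0)\le K^{-1}e^{\psi(0)}I<e^\ell I$.

Suppose that $Z$ has a positive maximum at $(x,z)$. Then $z\ne0$. Put $y=x+z$, $M=D^2u(x)$ and $N=D^2u(y)$, and choose coordinates in which $M=\diag(\lambda_i)$.

\medskip
\noindent\textbf{Step 1. The maximum is interior.} From $\rho(l-1)/K\le\Phi<2G\rho$ we get $l<1+\ell/4$. Since $\psi\ge\ell-1+4\ell|x|^2$, it follows that $\rho\le e^{l-\psi}<1$ and
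\begin{equation}\label{size}
t\ge e^{\ell/2+4\ell|x|^2},\qquad t<A\le\ell t.
\end{equation}
As $\phi''$ is decreasing, $\Phi\ge t\rho^2/2$. Taylor's formula gives $0<Z\le(e^{4\ell}-t)\rho^2/2$, so $|x|<1$.

\medskip
\noindent\textbf{Step 2. Conditions at the maximum.} By (\ref{DPhi}), the equations $D_zZ=0$ and $D_xZ=0$ read $Du(y)-Du(x)=Az=Mz+b\rho D\psi$. Thus
\begin{equation}\label{first}
(A-\lambda_i)\omega_i=b\psi_i.
\end{equation}
The second order condition is that, for all $\xi,\tau\in\R^n$,
\begin{equation}\label{second}
N[\xi+\tau]-M[\xi]-2\xi^TM\tau-u_{\xi\xi z}(x)-T[\tau+\psi_\xi z]+b\rho(\psi_\xi^2-\psi_{\xi\xi})\le0.
\end{equation}

With $\xi=0$ this says $N\le T$. So $N[\omega]\le t$ and $N\le AI$. Since $\tr N\ge-n\Lambda\ge-nA$, also $N\ge-2nAI$. By (\ref{size}), $t^3\ge2nA$. Lemma \ref{gain} and (\ref{c2}) now give
\begin{equation}\label{lower}
F(\widetilde N,y)\ge\frac{K\rho}{18\Lambda},\qquad\widetilde N:=N+(A-t)\omega\otimes\omega.
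\end{equation}

Next let $O=I-2\omega\otimes\omega$. In (\ref{second}) take $\xi=e_i$ and $\tau=-2\omega_i\omega$, so that $\xi+\tau=Oe_i$. We obtain
\begin{equation}\label{ith}
(ONO)_{ii}-\lambda_i+J_i\le u_{iiz}+b\rho\psi_{ii},
\end{equation}
where $J_i=4\lambda_i\omega_i^2-t(\rho\psi_i-2\omega_i)^2+b\rho\psi_i^2$. Let $d_i=1-\lambda_i/A$. By (\ref{first}), $b\psi_i=Ad_i\omega_i$ and $b\rho\psi_i^2=\nu Ad_i^2\omega_i^2$. Using $t\rho=(1+\gamma)b$ and then (\ref{c2}),
\begin{align}
J_i&=4(A-t)\omega_i^2+4\gamma Ad_i\omega_i^2-\gamma b\rho\psi_i^2\label{J1}\\
&=(A-t)\omega_i^2\Big[4+\frac\nu r(4d_i-\nu d_i^2)\Big].\label{J2}
\end{align}

\medskip
\noindent\textbf{Step 3. A lower bound for the $J_i$.} We show that
\begin{equation}\label{Jsum}
\sum_ia_iJ_i\ge(A-t)\sum_ia_i\omega_i^2-\kappa b\rho\sum_ia_i\lambda_i^2.
\end{equation}

\textbf{Case 1.} $0\le d_i\le3/2$. Then $4d_i-\nu d_i^2\ge-(\nu-2)d_i^2$, and (\ref{J2}), (\ref{c1}) give
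$$J_i\ge(4-d_i^2)(A-t)\omega_i^2\ge\tfrac74(A-t)\omega_i^2.$$

In the remaining cases $|\lambda_i|\ge A/2$. Now $\psi_i=8\ell x_i-\kappa\lambda_iu_i$, and $8\ell\le\kappa GA/2$ by (\ref{size}). So in these cases
\begin{equation}\label{large}
|\psi_i|\le2\kappa G|\lambda_i|\le\tfrac18|\lambda_i|,\qquad3\psi_i^2\le\kappa\lambda_i^2.
\end{equation}

\textbf{Case 2.} $d_i>3/2$, or $-r/(2\nu)\le d_i<0$. By (\ref{c2}), $4\gamma Ad_i\ge-2(A-t)$. Hence by (\ref{J1}),
$$J_i\ge2(A-t)\omega_i^2-b\rho\psi_i^2.$$

\textbf{Case 3.} $d_i<-r/(2\nu)$. Let $\mathcal I$ be the set of these indices. Here $\lambda_i=A(1+|d_i|)$, so by (\ref{large}) and (\ref{c1}),
\begin{equation}\label{small}
|\omega_i|=\frac{b|\psi_i|}{A|d_i|}\le\frac b8\Big(1+\frac{2\nu}r\Big)\le\frac1K.
\end{equation}
If $|d_i|\ge1$, then $4\gamma A|d_i|\omega_i^2\le2\nu Ad_i^2\omega_i^2=2b\rho\psi_i^2$. If $|d_i|\le1$, then $|\psi_i|\le A/4$, and
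$$4\gamma A|d_i|\omega_i^2=4\gamma b|\psi_i||\omega_i|\le\gamma Ab\le\frac{A-t}K.$$
In both situations (\ref{J1}) gives
$$J_i\ge-\frac{A-t}K-3b\rho\psi_i^2.$$

Put $S=\sum_{j\notin\mathcal I}a_j\omega_j^2$. By (\ref{small}), $\sum_{i\in\mathcal I}\omega_i^2\le n/K^2\le1/8$. For $i\in\mathcal I$ and $j\notin\mathcal I$ we have $\lambda_i>\lambda_j$, so $a_i\le a_j$ by (\ref{order}). Therefore $a_i\le2S$ for $i\in\mathcal I$, and $\sum_{i=1}^na_i\omega_i^2\le\frac54S$. Adding the three cases and using (\ref{large}),
$$\sum_ia_iJ_i\ge\Big(\frac74-\frac{2n}K\Big)(A-t)S-\kappa b\rho\sum_ia_i\lambda_i^2.$$
Since $K\ge4n$, this proves (\ref{Jsum}).

\medskip
\noindent\textbf{Step 4. The contradiction.} By (\ref{diff}),
$$\sum_ia_iu_{iiz}\le\Lambda\rho,\qquad\sum_ia_i\psi_{ii}\le8\ell+\Lambda-\kappa\sum_ia_i\lambda_i^2.$$
Multiply (\ref{ith}) by $a_i$, sum, and apply (\ref{Jsum}). The terms with $\sum a_i\lambda_i^2$ cancel. Since $O\omega=-\omega$ and $b\le1/K$, what remains is
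$$\sum_ia_i(O\widetilde NO-M)_{ii}\le\Lambda\rho+\frac{8\ell+\Lambda}K\rho\le(2\Lambda+64G)\rho.$$
On the other hand, concavity, orthogonal invariance, (H2) and (\ref{lower}) give
$$\sum_ia_i(O\widetilde NO-M)_{ii}\ge F(\widetilde N,x)-F(M,x)\ge\frac{K\rho}{18\Lambda}-\Lambda\rho.$$
Hence $C_0G/8\le K\le18\Lambda(3\Lambda+64G)$, which is false for large $C_0$. This proves (\ref{twopoint}).
\end{proof}

\section{A Priori Interior Hessian Estimates}

\subsection{Proof of Theorem \ref{T1}}
\begin{proof}
Let $G=1+\|Du\|_{L^\infty(B_{1/2})}$. Lemma \ref{grad} below, applied on balls of radius $1/4$, gives $G\le C(1+\osc_{B_1}u)$.

Let $d(x)=\frac12-|x|$, and let $x_0$ maximize $d^2\ln\max(\lambda_{\max},1)$ over $\overline B_{1/2}$. We may assume that the maximum is positive. Put $\ell=\ln\lambda_{\max}(x_0)$ and $R=d(x_0)/4$. On $B_{2R}(x_0)$ we have $d\ge d(x_0)/2$, and so $\lambda_{\max}\le e^{4\ell}$.

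The conclusion of Proposition \ref{key} fails for $R^{-2}u(x_0+Rx)$. Therefore $\ell<C_0(G/R)^2$, that is, $d(x_0)^2\ell<16C_0G^2$. It follows that $\lambda_{\max}(0)\le\exp(64C_0G^2)$. The other eigenvalues are controlled by $\Delta u\ge-n\Lambda$.
\end{proof}

\subsection{A Priori Interior Gradient Estimates}

The next argument is the usual one for Hessian equations; compare Chou-Wang \cite{CW01}.

\begin{lemma}\label{grad}
If (H1)--(H3) hold and $u\in C^3(\overline B_1)$ solves (\ref{eq}), then $|Du(0)|\le C(n,\Lambda)(1+\osc_{B_1}u)$.
\end{lemma}
\begin{proof}
Let $H=1+\osc_{B_1}u$, and assume that $0\le u\le H$ and $Du(0)\neq0$. Set $\zeta=1-|x|^2$, $\epsilon=(4+n\Lambda)^{-1}$ and $g(s)=-\epsilon\ln(2H-s)$. Then $g'\ge\epsilon/(2H)$, $g''=g'^2/\epsilon$, and $g$ oscillates by less than $1$ on $[0,H]$. It suffices to bound $\zeta|Du|$ by $CH$ at a maximum point of
$$W=\ln\zeta+\ln|Du|+g(u).$$
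At that point, with $D^2u$ diagonal,
$$\frac{\lambda_iu_i}{|Du|^2}=-g'u_i-\frac{\zeta_i}\zeta.$$
We may assume $\zeta|Du|>4\sqrt nH/\epsilon$. Choose $j$ with $|u_j|\ge|Du|/\sqrt n$. Then $g'|u_j|>2/\zeta$, so $\lambda_j<0$. By (H3), $a_j\ge1/\Lambda$, and so $\sum a_iu_i^2\ge|Du|^2/(n\Lambda)$. Using (\ref{diff}),
\begin{align*}
0\ge\sum_ia_iW_{ii}&\ge-\frac{6+\Lambda}{\zeta^2}+\sum_ia_i\Big[\frac{\lambda_i^2}{|Du|^2}+g'\lambda_i-2\Big(g'u_i+\frac{\zeta_i}\zeta\Big)^2+g''u_i^2\Big]\\
&\ge-\frac{22+\Lambda}{\zeta^2}-\frac14g'^2|Du|^2+n\Lambda g'^2\sum_ia_iu_i^2\\
&\ge-\frac{22+\Lambda}{\zeta^2}+\frac34g'^2|Du|^2.
\end{align*}
This is the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

We use Theorem \ref{T3}, whose proof in Section 5 does not depend on this subsection.

\begin{proof}
The set (\ref{bh}) is the smooth boundary of a symmetric convex domain, and $F_i$ is proportional to $\sum_{j\ne i}(\lambda_i+\lambda_j)^{-2}\le1$. Order the eigenvalues decreasingly. Then $\lambda_i+\lambda_n\le2\lambda_i^+$ for $i<n$, and $\lambda_{n-1}+\lambda_n\le\binom n2$. So (H3) holds. We now take $n=4$, write points as $(x,y)\in\R^3\times\R$, and trap a solution between two barriers that almost touch along $\{y=0\}$.

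\medskip
\noindent\textbf{Step 1. A solution in three variables.} Near $x_0=(1,0,0)$, with $r^2=x_1^2+x_2^2$, let
$$v_0=e^{x_3}\Big(\frac{r^2}2-1\Big),\qquad\tau=-2-x_3-\ln r^2.$$
The form of $v_0$ is that of Warren's entire solutions \cite{War16}. The eigenvalues of $D^2v_0$ are
$$\mu_1=e^{x_3}(1+r^2/2)>\mu_2=e^{x_3}>\mu_3=-e^{x_3}.$$
The first eigenvector $2e_r+re_3$ is parallel to $D\tau$. If $P$ is the projection onto the other two eigenvectors, then
\begin{equation}\label{drift}
PD\tau=0,\qquad-\tr(PD^2\tau)=\frac8{r^2(4+r^2)}>0.
\end{equation}
Thus $\tau$ acts as a time variable for the linearization of $\mu_2+\mu_3=0$, and $e^{-cG^2}$ will play the role of a Gaussian tail.

Consider, for the eigenvalues $\mu_i$ of $D_x^2v$, the equation
$$(\mu_2+\mu_3)\Big(1-\frac\epsilon{\mu_1+\mu_2}-\frac\epsilon{\mu_1+\mu_3}\Big)=\epsilon.$$
It is analytic near $(D^2v_0(x_0),\epsilon=0)$. The plane $\{x_2=0\}$ is noncharacteristic there, since $Pe_2=e_2$ at $x_0$. The Cauchy-Kovalevskaya theorem, with $\epsilon$ as an additional variable and the Cauchy data of $v_0$, gives an analytic solution $v(x,\epsilon)$ near $(x_0,0)$ with $v(\cdot,0)=v_0$. Take $\epsilon=1/G$. Then $u_0=Gv(\cdot,\epsilon)$ solves (\ref{bh}) in three variables, and the sum of its two smaller eigenvalues is $1+O(\epsilon)$.

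\medskip
\noindent\textbf{Step 2. A subsolution.} For small $\delta>0$ let $\Xi(\theta)=\int_{-\infty}^\theta\ln(1+e^{\delta\theta'})\,d\theta'$, so that $0<\Xi''\le\delta\min(1,\Xi')$. Define
$$V(s,\tau)=G^{-3}\big[\Xi(G^2\tau+Gs)+\Xi(G^2\tau-Gs)\big],$$
$$\underline u(x,y)=u_0(x)+\max_{s\in\R}\big[sy-V(s,\tau(x))\big].$$
We work in a small ball $B$ about $(x_0,0)$, independent of $G$, on which $-3\le\tau\le-1$. At the maximizing $s$ we have $y=V_s$. One of the two arguments of $\Xi$ is negative, and $\Xi'\le1$ there. Hence
\begin{equation}\label{V}
0<V_\tau\le G|y|+\frac2G,\qquad0<V_{ss}\le\delta\min\Big(V_\tau,\frac2G\Big),\qquad V_{\tau\tau}=G^2V_{ss}.
\end{equation}
For $(\xi,\eta)\in\R^3\times\R$,
$$D^2\underline u[(\xi,\eta)]=(D^2u_0-V_\tau D^2\tau)[\xi]-V_{\tau\tau}\tau_\xi^2+\frac{(\eta-V_{s\tau}\tau_\xi)^2}{V_{ss}}.$$
Since $V$ is convex, $V_{s\tau}^2\le V_{ss}V_{\tau\tau}$. Therefore
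\begin{equation}\label{block}
D^2\underline u\ge\diag\Big(G\big[D^2v-\alpha D^2\tau-\beta D\tau\otimes D\tau\big],\ \frac1{2V_{ss}}\Big),\qquad\alpha=\frac{V_\tau}G,\quad\beta=2GV_{ss}.
\end{equation}
By (\ref{V}), $\alpha$ and $\beta$ are small when $B$ and $\delta$ are small and $G$ is large.

The eigenvalues $\mu_i$ of the matrix in square brackets, and the corresponding projection $P$, are smooth in $(x,\epsilon,\alpha,\beta)$. In the rest of this step $c,C$ do not depend on $\delta$ or $G$. By (\ref{drift}), $\partial_\alpha(\mu_2+\mu_3)\ge c$. Also $\partial_\beta(\mu_2+\mu_3)=-|PD\tau|^2$, which is $O(\epsilon^2)$ at $\alpha=0$, because $PD\tau=0$ when $\epsilon=\alpha=0$. So $G(\mu_2+\mu_3)$ exceeds its value at $\alpha=\beta=0$ by at least $cV_\tau-CV_{ss}\ge cV_\tau/2$.

We compare the left side of (\ref{bh}) for the block matrix in (\ref{block}) with its value $1$ for $D^2u_0$. Put $m=\min(V_\tau,1)$, so that $V_{ss}\le\delta m$.
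\begin{itemize}
\item The term of the pair $(2,3)$ decreases by at least $cm$.
\item The terms of the pairs $(1,2)$ and $(1,3)$ increase by at most $C(\alpha+\beta)/G\le C(G^{-1}+\delta)m$.
\item Each of the three new terms is positive and at most $4V_{ss}\le4\delta m$, since $1/(2V_{ss})\ge G/(4\delta)$ and $|G\mu_i|\le CG$.
\end{itemize}
Fix $\delta$ small. For large $G$ the sum is at most $1$. Hence $F(D^2\underline u)\ge0$ in $B$.

\medskip
\noindent\textbf{Step 3. Conclusion.} Put $h=e^{-\delta G^2/2}$. Since $\Xi(\theta)\le e^{\delta\theta}/\delta$, we have $V(\pm1,\tau)\le h$ for large $G$. Since $\Xi'(\theta)\ge\delta\theta$, the relation $y=V_s$ forces $|s|\le CG$. As $V\geq0$,
$$|y|-h\le\underline u-u_0\le CG|y|.$$
Let $u$ be the smooth solution of (\ref{bh}) in $B$ with boundary values $\underline u$. For any smooth $w$, the function $u_0(x)+w(y)$ is a supersolution, because the pairs of eigenvalues of $D^2u_0$ already contribute $1$ to (\ref{bh}). Comparing with $\underline u$, and with smooth approximations of $u_0+CG|y|$, we get
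$$|y|-h\le u-u_0\le CG|y|\qquad\text{in }B.$$
Thus $\osc_Bu\le CG$, and $u(x_0,2h)+u(x_0,-2h)-2u(x_0,0)\ge2h$. So $u_{yy}\ge1/(2h)$ at some point within $2h$ of the center of $B$. We translate this point to the origin, rescale by a fixed factor, and rename $G$.
\end{proof}

\section{Dirichlet Problem}

\begin{proof}[Proof of Theorem \ref{T3}]
\textbf{Step 1.} We construct uniformly elliptic approximations that keep (H3). For $0<\delta\le1/2$ let
$$\Gamma_\delta=\Big\{\mu\in\R^n:\sum\mu_i^-\le\delta\sum\mu_i^+\Big\},\qquad F^\delta(\lambda,x)=\max_{\mu\in\Gamma_\delta}F(\lambda-\mu,x).$$
The set $\Gamma_\delta$ is a symmetric convex cone, on which $\sum\mu_i\ge\frac12\sum\mu_i^+$. By (\ref{trace}) the maximum is attained at some $\mu$ with $\sum\mu_i^+\le4n|\lambda|$. Hence $F\le F^\delta\le F+4n\delta|\lambda|$, and $F^\delta$ satisfies (H1) and (H2).

The concave function $F^\delta(\cdot,x)$ is touched from below at $\lambda$ by $F(\cdot-\mu,x)$. So it is differentiable there, with gradient $a=D_\lambda F(\lambda-\mu,x)$. The maximality of $\mu$ gives $a\cdot\mu=0$ and $a\cdot\mu'\ge0$ for all $\mu'\in\Gamma_\delta$. Taking $\mu'=e_i-\delta e_j$ we get $\min a_i\ge\delta\max a_i$, which is uniform ellipticity. Moreover
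$$0=a\cdot\mu\ge\delta\max_ja_j\sum_i\mu_i^+-\sum_ia_i\mu_i^-\ge\sum_i\big(\max_ja_j-a_i\big)\mu_i^-.$$
So $a_i=\max_ja_j\ge1/n$ if $\mu_i<0$. If $\mu_i\ge0$, then $(\lambda_i-\mu_i)^+\le\lambda_i^+$. Thus $F^\delta$ satisfies (H3) with constant $n\Lambda$.

Extend $F^\delta$ to all $x$ by the nearest point projection onto $\overline B_1$, and mollify it in $(\lambda,x)$ with a radial kernel of radius $\delta$. Call the result $\widetilde F^\delta$. For small $\delta$ we have $|F^\delta|\le1$ within distance $\delta$ of any zero of $\widetilde F^\delta$. Since the gradient is invariant under translation along $\one$, $\widetilde F^\delta$ satisfies (H1)--(H3) with constant $9n\Lambda$. It is smooth and uniformly elliptic, and it converges to $F$ locally uniformly.

\medskip
\noindent\textbf{Step 2.} By Perron's method \cite{CIL92} and the Evans-Krylov-Caffarelli theory \cite[Chapter 8]{CC95}, the equation $\widetilde F^\delta=0$ has a solution $u_\delta\in C^0(\overline B_1)\cap C^\infty(B_1)$ with boundary values $\varphi$. Let $\tilde\varphi$ be smooth on $\overline B_1$ with $|\tilde\varphi-\varphi|\le\epsilon$ on $\partial B_1$. By (\ref{trace}), the functions $\tilde\varphi\pm[\epsilon+C_{\tilde\varphi}(1-|x|^2)]$ are barriers for all small $\delta$. Together with Theorem \ref{T1}, this shows that a subsequence of $u_\delta$ converges uniformly to a viscosity solution $u\in C^0(\overline B_1)\cap C^{1,1}_{loc}(B_1)$ of (\ref{eq}). The limit obeys the estimate of Theorem \ref{T1} almost everywhere in $B_{1/2}$.

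On a bounded set of $\lambda$ the $F_i$ have a positive lower bound, so $F=F^\delta$ there for small $\delta$. Thus $u$ locally solves a concave uniformly elliptic equation, and $u\in C^2$ by \cite[Theorem 8.1]{CC95}. Its difference quotients solve linear equations with equicontinuous coefficients and right hand sides bounded by $\Lambda$. Hence $u\in W^{3,s}_{loc}$ for all $s<\infty$, and so $u\in C^{2,\alpha}_{loc}$ for all $\alpha<1$. If $F$ is smooth, Schauder theory makes $u$ smooth.

Any continuous viscosity solution with the same boundary values equals $u$, as we see by testing it with $u\pm\epsilon(1-|x|^2)$. Applying this on interior balls proves the assertions about arbitrary viscosity solutions.
\end{proof}

\section{Linear Combinations of the $\sigma_j$}

The polynomial $p$ in (\ref{poly}) is affine in each variable. For $I\subset\{1,\dots,n\}$ let $\partial_I=\prod_{i\in I}\partial_i$. The derivative $p^{(m)}=\partial_1\cdots\partial_mp$ is a polynomial of the same form, of degree $k-m$ in the last $n-m$ variables, and
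\begin{equation}\label{diag}
p^{(m)}(t\one)=\frac{(n-m)!}{n!}\,q^{(m)}(t).
\end{equation}
When $c_k>0$ we set
$$\cK(p)=\{\partial_Ip>0\text{ for }0\le|I|\le k\},\qquad\Sigma(p)=\{p=0,\ \partial_Ip>0\text{ for }1\le|I|\le k\}.$$
Taylor expansion along $\one$ shows that $\overline{\cK(p)}=\{\partial_Ip\ge0\text{ for all }I\}$.

An elliptic branch $\Sigma$ is a complete hypersurface whose normal has positive entries. Its projection onto $\one^\perp$ shortens tangent vectors by at most the factor $\sqrt n$, so it is a covering, hence a diffeomorphism. In particular $\Sigma$ meets the diagonal, and is therefore symmetric. Thus $\Sigma=\{F=0\}$ for a smooth symmetric $F$ with $F_i>0$ and $F(\lambda+t\one)=F(\lambda)+t$. Viscosity solutions are defined through this $F$.

\subsection{Proof of Theorem \ref{T5}}
\begin{proof}
We use the two lemmas of the appendix. Let $c=(c_0,\dots,c_{k-1})$ satisfy (R). By Lemma \ref{convex}, $\Sigma(p)$ is an elliptic branch through $r_0\one$ and bounds the convex set $\cK(p)$. So its canonical operator $F(\lambda,c)$ satisfies (H1). The inequalities that define $\Sigma(p)$ are strict. By the implicit function theorem $F$ is therefore smooth in $(\lambda,c)$, with
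$$F_i=\frac{\partial_ip}{\sum_m\partial_mp},\qquad\frac{\partial F}{\partial c_j}=\frac{\sigma_j}{\sum_m\partial_mp},$$
the right sides being evaluated at $\lambda-F\one$. Lemma \ref{ellip}, applied to the compact set $c(\overline B_1)$, gives (H2) and (H3) for $F(\lambda,c(x))$.
\end{proof}

\subsection{Singular solutions}

The following criterion is obtained with the barriers of Pogorelov \cite{Pog78} and Urbas \cite{Urb90}.

\begin{prop}\label{pog}
Let $F(\lambda)$ be smooth and satisfy (H1) and $F_i>0$. Suppose that for some $1\le m<n$, $\mu\in\R^{n-m}$ and $s>1$,
$$-Ct^{-s}\le F(t,\dots,t,\mu)\le0\qquad\text{for all large }t.$$
Then property (i) of Theorem \ref{T4} fails for the equation $F=0$.
\end{prop}
\begin{proof}
Write $x=(x',x'')\in\R^m\times\R^{n-m}$, and let $Q(x'')$ be the quadratic form with Hessian $\diag(\mu)$. Choose $\alpha\in(1,2)$ with $\alpha<(2-\alpha)s$, and let
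$$\underline u=Q+|x'|^\alpha(1+|x''|^2).$$
For small $|x|$ and $x'\ne0$, Cauchy's inequality gives $D^2\underline u\ge|x'|^\alpha I+\diag(t,\dots,t,\mu)$ with $t=c|x'|^{\alpha-2}$. So $F(D^2\underline u)\ge|x'|^\alpha-C|x'|^{(2-\alpha)s}\ge0$ near the origin. Since $\underline u\in W^{2,1}_{loc}$ and $F$ is concave, its mollifications $\underline u_\delta$ are subsolutions in a fixed small ball $\overline B$.

We use Guan's theorem \cite[Theorem 1.1]{Gua}. It states that the Dirichlet problem in a smooth bounded domain of $\R^n$, with smooth data, has a solution smooth up to the boundary under the following conditions: the operator is smooth, symmetric, elliptic and concave on an open symmetric convex cone containing the positive orthant; its supremum on the boundary of the cone is below the right hand side; and an admissible subsolution with the given boundary values exists. After adding a multiple of $|x|^2$ to the unknown we have $F(0)<0$, and by (\ref{trace}) the cone $\{\sigma_1>0\}$ will do. We obtain smooth solutions $u_\delta$ in $\overline B$ with boundary values $\underline u_\delta$.

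By (\ref{trace}), $u_\delta$ lies between $\underline u_\delta$ and the solution of $\Delta w=-nF(0)$ with the same boundary values. Both are bounded in $C^1(\overline B)$, because $\underline u\in C^{1,\alpha-1}$. So $|Du_\delta|\le C$ on $\partial B$, and then in $B$ by the maximum principle.

The functions $Q+2(|x'|^2+\epsilon)^{\alpha/2}$ are supersolutions, since $F(\lambda',\mu)\le0$ for all $\lambda'\in\R^m$. Hence a subsequential limit $u$ of the $u_\delta$ satisfies $|x'|^\alpha\le u-Q\le2|x'|^\alpha$. It is not $C^{1,1}$ near the origin, as it would be if (i) held.
\end{proof}

\begin{remark}\label{power}
For the equation $\sum\lambda_i^{-s}=1$ with $\lambda_i>0$ and $s>0$, $F_i$ is comparable to $\lambda_i^{-1-s}$. Theorem \ref{T1} applies if $s\le1$. Proposition \ref{pog} applies if $s>1$, with $m=1$ and $\mu=(n-1)^{1/s}\one$. So the power in (H3) is sharp.
\end{remark}

\subsection{Proof of Theorem \ref{T4}}
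\begin{proof}
Theorems \ref{T5} and \ref{T3} give (iii)$\Rightarrow$(iv)$\Rightarrow$(ii).

Assume (ii), and take smooth solutions $u_j$ in $B_1$ with $u_j(0)=0$ and uniformly bounded gradients. A subsequence converges uniformly to a viscosity solution $u$, which is smooth. Savin's theorem \cite{Sav07} gives interior $C^{2,\alpha}$ bounds for uniformly small solutions of a smooth elliptic equation that is uniformly elliptic near its zero solution. Applied to $u_j-u$, it bounds $D^2u_j(0)$ along the subsequence. So (ii)$\Rightarrow$(i).

It remains to show that (i) fails if (iii) fails. Then $k\ge2$. We choose the sign of $p$ so that $\partial_ip>0$ on $\Sigma$.

\medskip
\textbf{Case 1.} $\partial_1\partial_2p$ vanishes at some $\lambda^0\in\Sigma$. Let $I\subset\{3,\dots,n\}$ be a minimal set with $\partial_Ip^{(2)}(\lambda^0)\ne0$. It is nonempty. If only the variables in $I$ are moved, $p^{(2)}$ is a nonzero multiple of $\prod_{i\in I}(\lambda_i-\lambda_i^0)$. So $p^{(2)}$ has noncritical zeros arbitrarily close to $\lambda^0$, and we can adjust $\lambda_1$ to stay on $\Sigma$. After moving $\lambda^0$ and relabeling, we may assume $p^{(2)}(\lambda^0)=0$ and $p^{(3)}(\lambda^0)\ne0$.

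Freeze $\lambda_i=\lambda_i^0$ for $i>3$, and put $\mu_i=\lambda_i-\lambda_3^0$ for $i\le3$. Then $p$ is a nonzero multiple of
$$\tilde p=\mu_1\mu_2\mu_3-b(\mu_1+\mu_2+\mu_3)-c$$
for some constants $b,c$. On $\{\mu_3=0\}$ we have $\partial_1\tilde p=-b$, so $b\neq0$. The line $L=\{\mu_3=0,\ \mu_1+\mu_2=-c/b\}$ lies in the zero set and passes through $\lambda^0$, so it lies in $\Sigma$. Along $L$ the derivative $\partial_3\tilde p=\mu_1\mu_2-b$ must have the sign of $-b$. This forces $b>0$ and $c^2<4b^3$.

Define $\Theta\in(-\pi/2,\pi/2)$ by $\sin\Theta=c/(2b^{3/2})$, and substitute $\mu_i=\sqrt b(\kappa_i\cos\Theta-\sin\Theta)$. Then
$$\tilde p=b^{3/2}\cos^2\Theta\,\big[\cos\Theta\,(\sigma_3-\sigma_1)(\kappa)+\sin\Theta\,(1-\sigma_2)(\kappa)\big].$$
This vanishes on the connected surface $\sum_{i\le3}\arctan\kappa_i=\Theta$, which meets $L$ at $\kappa=(0,0,\tan\Theta)$. So the surface lies in $\Sigma$. Hence there is a fixed quadratic $Q$ such that $\sqrt b\cos\Theta\,v(x_1,x_2,x_3)+Q(x)$ solves our equation whenever $v$ solves the special Lagrangian equation with phase $\Theta$. For each $|\Theta|<\pi/2$, Wang-Yuan \cite{WY13} constructed smooth solutions $v$ in $B_1\subset\R^3$ with uniformly bounded gradients and $|D^2v(0)|\to\infty$. So (i) fails.

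\medskip
\textbf{Case 2.} $\partial_1\partial_2p$ does not vanish on $\Sigma$. Replacing $u$ by $-u$ and $p(\lambda)$ by $-p(-\lambda)$ if necessary, we may assume that it is positive.

Through each point of $\Sigma$ there is then a branch of a hyperbola in the $(\lambda_1,\lambda_2)$ plane that lies in $\Sigma$, and along which $\lambda_1\to+\infty$. For $j\geq2$, the function $\partial_2\cdots\partial_jp$ is affine in $\lambda_1$ along this curve, with constant slope $p^{(j)}$. By induction on $j$ and symmetry, all $\partial_Ip\ge0$ on $\Sigma$. In particular $c_k>0$, and Taylor expansion along $\one$ gives $\{F>0\}=\cK(p)$.

For $0\le m\le k-1$ let $\lambda^m(t,s)$ be the vector with $m$ entries $t$ followed by $n-m$ entries $s$, and let
$$r_m=\inf\{s:\lambda^m(t,s)\in\cK(p)\text{ for some }t\}.$$
By (\ref{diag}), $q^{(m)}(s)$ and $q^{(k-1)}(s)$ are positive for $s>r_m$. So $r_m$ is finite. Since $F_i>0$, we have $r_0\ge\dots\ge r_{k-1}$. Also $r_0\one\in\Sigma$. The number $\epsilon(t)=-F(\lambda^m(t,r_m))$ is nonnegative and tends to $0$ as $t\to\infty$. Expanding $p=0$ at the point $\lambda^m(t,r_m)+\epsilon(t)\one$ gives
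\begin{equation}\label{expand}
\sum_{j=0}^m\binom mj\frac{(n-j)!}{n!}(t-r_m)^j\,q^{(j)}(r_m+\epsilon(t))=0.
\end{equation}
Letting $t\to\infty$ we find $q^{(m)}(r_m)=0$. So $r_m$ is the largest real root of $q^{(m)}$.

We next show that $F$ is concave. Define $q_\delta$ by $q_\delta^{(k)}=q^{(k)}$ and $q_\delta^{(j)}(t)=\int_{r_j+(k-j)\delta}^tq_\delta^{(j+1)}$ for $j<k$. The corresponding polynomials $p_\delta$ satisfy (R) and converge to $p$. Any two points of $\cK(p)$ lie in $\cK(p_\delta)$ for small $\delta$, and this set is convex by Lemma \ref{convex}. So the segment between them lies in $\overline{\cK(p)}$. Thus $\{F\ge0\}$ is convex, and $F$ is concave.

Since (iii) fails, there is a largest $m\in\{1,\dots,k-1\}$ with $r_{m-1}=r_m$. For this $m$ we have $q^{(m+1)}(r_m)>0$ and $q^{(m-1)}(r_m+\epsilon(t))\ge0$. Then (\ref{expand}) gives $q^{(m)}(r_m+\epsilon(t))\le Ct^{-2}$, and so $\epsilon(t)\le Ct^{-2}$. Proposition \ref{pog}, with $s=2$ and $\mu=r_m\one$, shows that (i) fails.
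\end{proof}

\appendix
\section{Two algebraic lemmas}

Here $c_k=1$. When $k=n$, the convexity in the next lemma is a theorem of Lin \cite{Lin23}. We give a short proof for all $k$.

\begin{lemma}\label{convex}
Suppose that (R) holds. Then $\cK(p)$ is convex, and $\partial\cK(p)=\Sigma(p)$ is an elliptic branch through $r_0\one$. If $k\ge2$, then $p(0,\lambda')<0$ for all $\lambda'\in\Sigma(p^{(1)})$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=1$ being clear. By (\ref{diag}), the lemma applies to $p^{(1)}$. Write $p=\lambda_1p^{(1)}(\lambda')+B(\lambda')$.

If $\lambda_i>\lambda_j$ at a point of an elliptic branch, we can decrease $\lambda_i$ and increase $\lambda_j$ within the branch until they are equal. We call this a symmetrization. It stays in any cube $[s_1,s_2]^n$ that contains the initial point.

\medskip
\noindent\textbf{Step 1.} The identity $\partial_jp-\partial_1p=(\lambda_1-\lambda_j)\partial_1\partial_jp$ shows that $\partial_jB=-\lambda_j\partial_jp^{(1)}$ on $\Sigma(p^{(1)})$. Along a symmetrization in $\Sigma(p^{(1)})$, therefore,
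$$dB=-(\lambda_i-\lambda_j)\,\partial_ip^{(1)}\,d\lambda_i>0.$$
So the maximum of $B$ over the part of $\Sigma(p^{(1)})$ in a cube is attained at the diagonal point $r_1\one$. There $B=q(r_1)$, which is negative because $q$ increases on $[r_1,r_0]$. This proves the last assertion.

\medskip
\noindent\textbf{Step 2.} By Step 1, the function $h=-B/p^{(1)}$ on $\cK(p^{(1)})$ tends to $+\infty$ at each boundary point. Its graph is thus closed, connected and relatively open in $\{p=0\}$. So it is a component of $\{p=0\}$. It contains $r_0\one$, and is therefore symmetric. On the graph $\partial_Ip>0$ if $1\in I$ and $|I|\le k$, hence by symmetry whenever $1\le|I|\le k$. So the graph is $\Sigma(p)$, and the open region above it is $\cK(p)$.

\medskip
\noindent\textbf{Step 3.} As $\cK(p^{(1)})$ is convex, it remains to show that $\Sigma(p)$ has positive definite second fundamental form. This is true at $r_0\one$, where $D^2p[\xi]=-p^{(2)}|\xi|^2$ for $\xi\perp\one$.

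Let $\lambda''=(\lambda_3,\dots,\lambda_n)$. By induction $p^{(1)}=p^{(2)}\cdot(\lambda_2-h_1(\lambda''))$ with $h_1$ convex. Put $X=\lambda_1-h_1$ and $Y=\lambda_2-h_1$. These are positive on $\Sigma(p)$, and $p=p^{(2)}\cdot(XY-R)$ for some function $R(\lambda'')$. The defining function $g=\sqrt R-\sqrt{XY}$ satisfies
$$D^2g[\xi]=\frac{\sqrt{XY}}4\Big(\frac{X_\xi}X-\frac{Y_\xi}Y\Big)^2+\Big(\frac{X+Y}{2\sqrt{XY}}\,D^2h_1+D^2\sqrt R\Big)[\xi''].$$
The quantities $X_\xi/X-Y_\xi/Y$ and $\xi''$ are coordinates on the tangent space. So the second fundamental form is positive definite exactly when the last matrix is. A symmetrization of $\lambda_1,\lambda_2$ fixes $\lambda''$, lowers the coefficient of $D^2h_1\ge0$ to $1$, and strictly lowers $\sigma_1$.

Hence the closed set where definiteness fails is preserved by symmetrizations. If it met a cube, a point minimizing $\sigma_1$ on the intersection would be the diagonal point $r_0\one$. This is impossible.
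\end{proof}

Condition (R) is open in the coefficients. Indeed, $q^{(j)}$ is negative at $r_{j+1}$ and increasing beyond it, and by downward induction on $j$ this persists under perturbation.

\begin{lemma}\label{ellip}
Let $(c_0,\dots,c_{k-1})$ range over a compact set on which (R) holds. There is a constant $\Lambda$ such that on $\Sigma(p)$,
$$\sum_j\partial_jp\le\Lambda(1+\lambda_i^+)^2\,\partial_ip\quad(1\le i\le n),\qquad|\sigma_i|\le\Lambda\sum_j\partial_jp\quad(0\le i<k).$$
\end{lemma}
\begin{proof}
It suffices to show that every sequence of polynomials $p$ and points $\lambda\in\Sigma(p)$ has a subsequence along which these bounds hold. We omit the index of the sequence, and order $\lambda_1\ge\dots\ge\lambda_n$. From $p^{(k-1)}=\lambda_k+\dots+\lambda_n+c_{k-1}\ge0$ we get $|\lambda_j|\le C(1+\lambda_k^+)$ for $j\ge k$.

Along a subsequence, either $\lambda_k$ is bounded and we put $s=1$, or $\lambda_k\to\infty$ and we put $s=\lambda_k$. Let $\mu=\lambda/s$. We may assume that the coefficients of $p$ converge, that $\mu_1,\dots,\mu_m\to+\infty$ for some $0\le m\le k-1$, and that $(\mu_{m+1},\dots,\mu_n)\to Q$. Let $\bar p$ be the limit of the polynomials $s^{-k}p(s\,\cdot)$. Write
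$$p(\lambda)=s^k\,\Pi\,H(\mu_1^{-1},\dots,\mu_m^{-1},\mu_{m+1},\dots,\mu_n),\qquad\Pi=\mu_1\cdots\mu_m,$$
where $H$ is a polynomial with convergent coefficients. Since $H=0$ at our points, $\bar p^{(m)}(Q)=0$, and
$$\partial_ip=-s^{k-1}\Pi\,\mu_i^{-2}H_i\quad(i\le m),\qquad\partial_ip=s^{k-1}\Pi\,H_i\quad(i>m).$$
Moreover $H_i\to\bar p^{(m-1)}(0,Q)$ for $i\le m$, and $H_i\to\partial_i\bar p^{(m)}(Q)$ for $i>m$.

We claim that none of these limits is zero. Given the claim, $\sum\partial_jp$ is comparable to $s^{k-1}\Pi$. Both bounds then follow, since $\mu_i\le\lambda_i$ for $i\le m$, and $|\sigma_i(\lambda)|\le Cs^i\Pi$.

If $s=1$, then $\bar p$ satisfies (R), and all derivatives of $\bar p^{(m)}$ are nonnegative at $Q$. So $Q\in\partial\cK(\bar p^{(m)})$. The claim follows from Lemma \ref{convex}, applied to $\bar p^{(m)}$ and, if $m\geq1$, to $\bar p^{(m-1)}$.

If $s\to\infty$, then $\bar p=\sigma_k$. Put $l=k-m$. Then $\sigma_l(Q)=0$, and the first $l$ entries of $Q$ are at least $1$. The limits are $\sigma_{l+1}(Q)$ and $\sigma_{l-1}(Q|i)$, where $Q|i$ is $Q$ with one entry deleted. Recall that a real vector with at least $j$ nonzero entries cannot have $\sigma_j=\sigma_{j+1}=0$; this follows from Rolle's theorem for the real-rooted polynomial $\sum_d\sigma_dt^d$. So $\sigma_{l+1}(Q)\ne0$. If $\sigma_{l-1}(Q|i)=0$, then $\sigma_l(Q|i)=\sigma_l(Q)=0$, although $Q|i$ has at least $l-1$ nonzero entries. This contradiction proves the claim.
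\end{proof}

\end{document}
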